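\documentclass[preprint,11pt]{elsarticle}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.35cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\om}{\widehat\omega}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\UA}{\operatorname{UA}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

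\begin{document}

\begin{frontmatter}
\title{The Dimension Spectrum of Weighted Uniform Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w=(w_1,w_2)$ be a weight with $w_1>w_2>0$. For every
$1<\sigma\le1/w_1$, we determine the Hausdorff and packing dimensions
of the set of totally irrational vectors in $\R^2$ whose weighted
uniform exponent equals $\sigma$. This covers all possible exponents
above the Dirichlet exponent. The Hausdorff dimension is piecewise
algebraic with five branches, three of which do not arise as separate
branches for equal weights. A version of Jarn\'ik's identity in which
the weights change gives both spectra for one linear form as well. In
every dimension $d\ge2$ and for every weight, we show that the vectors
with exponent at least $1+\eps$ have Hausdorff dimension below
$d-(1+\max_iw_i)^{-1}$ by an amount of exact order $\sqrt\eps$. The
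planar proof balances coverings around rational points against
coverings along rational lines.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Fix a weight
\[
 w=(w_1,w_2),\qquad w_1\ge w_2>0,\qquad w_1+w_2=1.
\]
For $x\in\R^2$ and $Q\ge1$, put
\begin{equation}\label{eq:exponent}
 \Delta_x(Q)=\min_{\substack{(p,q)\in\Z^2\times\Z\\1\le q\le Q}}
 \ \max_i|qx_i-p_i|^{1/w_i},
 \qquad
 \om_w(x)=\liminf_{Q\to\infty}\frac{-\log\Delta_x(Q)}{\log Q}.
\end{equation}
The set $\Sing_w(2)$ of $w$-singular vectors is defined by
$Q\Delta_x(Q)\to0$, and $\om_w(x)$ is the \emph{weighted uniform
exponent} of $x$. Let $u_x$ be the linear map $(p,q)\mapsto(p-qx,q)$.
Singularity means that the trajectory
$\diag(e^{w_1t},e^{w_2t},e^{-t})u_x\Z^3$ diverges in the space of
lattices, and $\om_w(x)>1$ means that it does so at linear speed.

We call $x$ \emph{totally irrational} if it lies on no rational line.
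Such vectors satisfy $1\le\om_w(x)\le1/w_1$, by Dirichlet's theorem and
the irrationality of $x_1$. We study the sets
\[
 E_w(\sigma)=\{x\text{ totally irrational}:\om_w(x)\ge\sigma\},
 \qquad
 E^=_w(\sigma)=\{x\in E_w(\sigma):\om_w(x)=\sigma\}.
\]

For equal weights, estimates for their dimensions go back to Baker
\cite{Baker}. Cheung \cite{Cheung} proved that singular pairs have
Hausdorff dimension $4/3$. Bugeaud, Cheung, and Chevallier (BCC)
\cite{BCC} found the Hausdorff dimension $2-\sigma$ for
$\sigma\ge\sqrt2$. Das, Fishman, Simmons, and Urba\'nski (DFSU) then
obtained the Hausdorff and packing dimensions for all $\sigma$ from
their variational principle \cite[Section~3.2]{DFSU}.

For unequal weights, Liao, Shi, Solan, and Tamam (LSST) \cite{LSST}
proved
\begin{equation}\label{eq:LSST}
 \dim_H\Sing_w(2)=s_w:=2-\frac1{1+w_1}.
\end{equation}
In $\R^d$ the dimension is $d-(1+\max_iw_i)^{-1}$, by Kim--Park
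\cite{KimPark} and Yang--Zhu \cite{YangZhu}. Less is known when a rate
is imposed. For a positive function $\Phi$, let $\UA_w(\Phi)$ be the set
of $x$ with $\Delta_x(Q)\le\Phi(Q)$ for all large $Q$. Yang
\cite[Theorem~1.2]{Yang} showed that this set still has dimension $s_w$
for $\Phi(Q)=Q^{-1}\exp(-\mu(\log Q)^\nu)$ with $\mu>0$ and $0<\nu<1$.
He left open the endpoint $\nu=1$, which is the case of exponents above
$1$. For such exponents, Aggarwal and Ghosh \cite{AG} gave upper bounds
for the packing dimension. The DFSU principle requires equal weights,
and Solan's extension \cite{Solan} computes dimensions in a metric
adapted to the flow, on a larger group. We know of no earlier exact value
of $\dim_HE_w(\sigma)$ with $w_1>w_2$ and $1<\sigma\le1/w_1$.

We determine all these values. Assume $1<\sigma\le1/w_1$ and $\sigma<2$;
the last condition is automatic when $w_1>w_2$. Put
\begin{equation}\label{eq:parameters}
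 \alpha=\sigma w_1,\qquad\beta=\sigma w_2,\qquad
 \eps=\sigma-1,\qquad\gamma=\alpha-\beta,\qquad a=1-\alpha.
\end{equation}
Consider the inequalities
\begin{align}
 (1+a)c+\gamma\min\{c,1\}-1&\ge ac\,\theta+\eps/\theta,\label{eq:A}\\
 (1+\alpha)c-1&\ge(a+\gamma c)c\,\theta+\eps/\theta.\label{eq:B}
\end{align}
Call $(c,\theta)\in[0,2]\times(0,1]$ \emph{admissible} if it satisfies
\eqref{eq:A} and, when $c<1$, also \eqref{eq:B}. Let $c_w(\sigma)$ be the
least $c$ occurring in an admissible pair.

\begin{theorem}\label{thm:main}
For all such $w$ and $\sigma$,
\[
 \dim_HE_w(\sigma)=\dim_HE^=_w(\sigma)=2-c_w(\sigma).
\]
\end{theorem}

The parameter $\theta$ can be eliminated. The number $c=c_w(\sigma)$
satisfies
\begin{equation}\label{eq:table}
\begin{aligned}
 c&=2\beta&&\text{if }c\ge1,\ ac\le\eps,\\
 (1+a)c+\gamma-1&=2\sqrt{\eps ac}&&\text{if }c\ge1,\ ac\ge\eps,\\
 (2-\beta)c-1&=2\sqrt{\eps ac}&&\text{if }c<1,\ \gamma^2c\le\eps a,\\
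 (1+a)c-1&=\eps a/\gamma
   &&\text{if }c<1,\ \eps a\le\gamma^2c\le\eps(a+\gamma c),\\
 (1+\alpha)c-1&=2\sqrt{\eps c(a+\gamma c)}
   &&\text{if }c<1,\ \eps(a+\gamma c)\le\gamma^2c.
\end{aligned}
\end{equation}
In particular, as $\sigma\downarrow1$,
\[
 \dim_HE_w(\sigma)
 =s_w-\frac{2\sqrt{w_1(1+w_2)}}{(1+w_1)^2}\sqrt{\sigma-1}+O(\sigma-1).
\]
At the largest exponent, where $\beta=w_2/w_1<1$,
\[
 \dim_HE_w(1/w_1)=
 \begin{cases}
 2-2\beta,&\beta\ge1/2,\\
 2-\bigl(2-2\sqrt{\beta(1-\beta)}\bigr)^{-1},&\beta\le1/2.
 \end{cases}
\]
Thus the largest exponent is attained on a set of positive Hausdorff
dimension whenever the weights differ. This dimension exceeds $1$ when
$w_1>2/3$.

\begin{theorem}\label{thm:packing}
For all such $w$ and $\sigma$, the packing dimensions are
\[
 \dim_PE_w(\sigma)=\dim_PE^=_w(\sigma)
 =\max\left\{1,\ 2-\frac{\sigma}{2-\beta},\ 2-\frac1{2-2\beta}\right\}.
\]
\end{theorem}

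For $w_1=w_2$ these are the results of BCC and DFSU, which our proofs do
not use. We describe a vector by an alternating chain of rational points
and rational lines. This description originates with Khintchine
\cite{Khintchine} and Jarn\'ik \cite{Jarnik}, and it underlies the planar
arguments in \cite{Cheung,BCC,LSST,YangZhu}. Two further steps are needed
here. First, for unequal weights and power rates, the usual covering by
rectangles around the points is not always sharp. A covering along the
lines competes with it, and a suitable average of the two gives
\eqref{eq:B}. Second, a Euclidean square sees many levels of the chain at
once. We estimate its measure level by level and show that nothing is
lost at the optimal parameters.

Theorem~\ref{thm:main} settles the endpoint in \cite{Yang} and gives the
dimension for all subpower rates.

\begin{corollary}\label{cor:rates}
Suppose that $Q\Phi(Q)\to0$ and $-\log\Phi(Q)/\log Q\to\sigma<1/w_1$.
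Then $\dim_H\UA_w(\Phi)$ equals $s_w$ if $\sigma=1$, and
$\max\{1,2-c_w(\sigma)\}$ if $\sigma>1$.
\end{corollary}

For one linear form, let $\om^*_w(x)$ be the supremum of those $\tau$ for
which
\[
 |b_1|\le Q^{w_1},\qquad|b_2|\le Q^{w_2},\qquad
 |b_1x_1+b_2x_2+b_3|\le Q^{-\tau}
\]
has a nonzero integer solution for all large $Q$. Marnat \cite{Marnat}
showed that Jarn\'ik's identity has no analogue for a fixed unequal
weight, and German \cite{German} replaced it by inequalities. An identity
does hold if the weight is allowed to change.

\begin{corollary}\label{cor:dual}
Let $1<\tau<\infty$, and put $\sigma=2-1/\tau$ and
$w'=\sigma^{-1}(1-w_2/\tau,\,1-w_1/\tau)$. The sets of totally irrational
$x$ with $\om^*_w(x)\ge\tau$ and with $\om^*_w(x)=\tau$ are
$E_{w'}(\sigma)$ and $E^=_{w'}(\sigma)$, respectively. Their dimensions
are therefore given by Theorems~\ref{thm:main} and~\ref{thm:packing}.
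\end{corollary}

Finally, the square-root behavior persists in all dimensions, with
$\om_w$ defined as in \eqref{eq:exponent}. For equal weights this is due
to DFSU \cite[Section~3.2]{DFSU}.

\begin{theorem}\label{thm:higher}
Let $d\ge2$, and let $w_1\ge\dots\ge w_d>0$ have sum $1$. There is
$C=C(w)\ge1$ such that, for all sufficiently small $\eps>0$,
\[
 C^{-1}\sqrt\eps\le
 d-\frac1{1+w_1}-\dim_H\{x\in\R^d:\om_w(x)\ge1+\eps\}
 \le C\sqrt\eps.
\]
\end{theorem}

In particular, the vectors with $\om_w(x)>1$ have the same Hausdorff
dimension as the whole weighted singular set.

\emph{Organization of the paper.}
Section~2 introduces the chains and studies $c_w$. Section~3 proves the
planar upper bounds, and Section~4 constructs sets attaining them.
Section~5 combines the two. Section~6 treats linear forms, and
Section~7, which is independent of the others, proves
Theorem~\ref{thm:higher}.

\section{Chains and the codimension function}

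In Sections~2--6, implied constants may depend on $w$ and $\sigma$. We
write $(\alpha_1,\alpha_2)=(\alpha,\beta)$ and use freely that
\[
 a+\gamma=1-\beta=\alpha-\eps,\qquad a+1-\beta=1-\eps,\qquad
 0\le a<\tfrac12,\qquad\beta<1.
\]
For $v=(p_1,p_2,q)\in\Z^3$ with $q\ge1$, put $q(v)=q$ and
$\wh v=(p_1,p_2)/q$. A \emph{line} is a primitive vector
$L=(b_1,b_2,b_3)\in\Z^3$ with $(b_1,b_2)\ne0$, identified with the zero
set of $L(x)=b_1x_1+b_2x_2+b_3$. We need three elementary facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item If $v$ is primitive, then $(b_1,b_2,b_3)\mapsto(b_1,b_2)$ maps
$v^\perp\cap\Z^3$ bijectively onto a lattice of covolume $q(v)$.
\item If $z\in\Z^3$ is primitive, the cross product of two vectors of
$z^\perp\cap\Z^3$ is an integer multiple of $z$. It equals $\pm z$
exactly when they form a basis.
\item The first two coordinates of $v\times v'$ are
$q(v)q(v')(\wh v_2-\wh v'_2)$ and $q(v)q(v')(\wh v'_1-\wh v_1)$.
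\end{enumerate}

\subsection{Chains of points and lines}

Let $\cU$ be the set of totally irrational $x$ with
$\Delta_x(Q)\le Q^{-\sigma}$ for all large $Q$.

\begin{lemma}\label{lem:chain}
There is $k_0>1$ with the following property. For each $x\in\cU$ there
are distinct primitive vectors $y_j$, lines $L_j$, and positive integers
$h_j,\ell_j$ \textup{(}$j\ge0$\textup{)} such that
$h_j=\lceil\log q(y_j)\rceil$ and
\begin{equation}\label{eq:chain-sizes}
 |x_i-\wh y_{j,i}|\ll e^{-h_j-\alpha_i\ell_j},\qquad
 |b_1(L_j)|\le2e^{(1-\beta)\ell_j},\qquad
 |b_2(L_j)|\le2e^{a\ell_j}.
\end{equation}
For $j\ge1$, the lines $L_{j-1}$ and $L_j$ are distinct and pass through
$\wh y_j$, and
\begin{equation}\label{eq:chain-growth}
 \ell_{j-1}\le h_j\le\ell_j,\qquad
 h_j\le a\ell_{j-1}+(1-\beta)\ell_j+4,\qquad
 \ell_j\ge k_0\ell_{j-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q_1<q_2<\cdots$ be the points at which $\Delta_x$ drops, and let
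$v_n=(p_n,q_n)$ be corresponding minimizers. They are primitive. Letting
$Q\uparrow q_{n+1}$ gives, for large $n$,
\begin{equation}\label{eq:best}
 |q_mx_i-p_{m,i}|\le q_{n+1}^{-\alpha_i}\qquad(m\ge n).
\end{equation}
By (F3), the line through $\wh v_n$ and $\wh v_{n+1}$ satisfies
\begin{equation}\label{eq:best-line}
 |b_1|\le2q_{n+1}^{1-\beta},\qquad|b_2|\le2q_{n+1}^{1-\alpha}.
\end{equation}
Since $x$ lies on no rational line, $v_{n-1},v_n,v_{n+1}$ are independent
for infinitely many $n$. List all sufficiently large such indices as
$n_0<n_1<\cdots$. Put $y_j=v_{n_j}$ and
$\ell_j=\lceil\log q_{n_j+1}\rceil$, and let $L_j$ be the line containing
$\wh v_n$ for $n_j\le n\le n_{j+1}$.

Only the last two inequalities of \eqref{eq:chain-growth} remain to be
checked. By (F2), the third coordinate of $L_{j-1}\times L_j$ is a
nonzero multiple of $q(y_j)$. As $a\le1-\beta$, this gives
$q(y_j)\le8e^{a\ell_{j-1}+(1-\beta)\ell_j}$. Together with
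$h_j\ge\ell_{j-1}$ we obtain $(1-\beta)\ell_j\ge\alpha\ell_{j-1}-4$, which
suffices because $\alpha>1-\beta$.
\end{proof}

\subsection{The optimal parameters}

\begin{lemma}\label{lem:parameters}
The function $c_w$ is well defined and continuous, and it satisfies
\eqref{eq:table}. Moreover, there are admissible pairs $(c,\theta)$ with
$c$ arbitrarily close to $c_w(\sigma)$, with $\theta<1$, and such that
either $\gamma\theta\ge\eps$ or
\begin{equation}\label{eq:long-step}
 \alpha\theta\ge\eps\quad\text{and}\quad(1+2\gamma)\theta\ge\gamma+\eps.
\end{equation}
\end{lemma}

\begin{proof}
The pair $(\max\{1,2\beta\},1)$ is admissible. Admissibility is a closed
condition on $(\sigma,c,\theta)$ and forces $\theta\ge\eps/3$. Hence the
minimum exists and is lower semicontinuous in $\sigma$. The left side
minus the right side is strictly increasing in $c$ in \eqref{eq:A}, and
also in \eqref{eq:B} for $c\le1$. This gives upper semicontinuity. Now
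put $c=c_w(\sigma)$.

If $c<1$, the two inequalities together say
\begin{equation}\label{eq:combined}
 (1+\alpha)c-1\ge ac\theta+\eps/\theta+c\max\{\eps,\gamma c\theta\}.
\end{equation}
This fails at $\theta=1$, where the two sides of \eqref{eq:B} differ by
$(c-1)(\sigma-\gamma c)<0$. The right side is convex on $(0,\infty)$, so
its minimizer $\theta$ lies in $(0,1)$. Equality holds there, by
minimality of $c$. Under the conditions in the last three rows of
\eqref{eq:table}, the minimizer is respectively
\[
 \sqrt{\frac\eps{ac}},\qquad\frac\eps{\gamma c},\qquad
 \sqrt{\frac\eps{c(a+\gamma c)}}.
\]
Substitution gives those rows.

If $c\ge1$, take the minimizer $\theta=\min\{1,\sqrt{\eps/(ac)}\}$ of the
right side of \eqref{eq:A}, with $\theta=1$ if $a=0$. The first two rows
express equality in \eqref{eq:A}. For $c>1$, equality follows from
minimality. If $c=1$ and \eqref{eq:A} were strict, it would be strict for
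some $\theta'<1$, and then $\eps/\theta'<1-\beta$. The two sides of
\eqref{eq:B} would differ by $(1-\theta')(1-\beta-\eps/\theta')>0$, and
$c$ could be decreased.

Suppose that the chosen $\theta$ satisfies $\theta<1$ and
$\gamma\theta<\eps$. In both cases it is then a critical point of
$ac\theta+\eps/\theta$, so $\eps=ac\theta^2$. Since
$ac\le\max\{a,2\alpha(1-\alpha)\}\le1/2$, we get $\eps\le\theta/2$ and
$\gamma<\eps/\theta\le\theta/2$. This proves \eqref{eq:long-step}.
Finally, if $\theta=1$, then $c\ge1$ and \eqref{eq:long-step} holds
strictly. We increase $c$ slightly and then decrease $\theta$ slightly.
\end{proof}

\section{Two coverings and the upper bounds}

Given sequences $(h_j)$ and $(\ell_j)$, put $S_j=\ell_1+\dots+\ell_j$ and
\begin{equation}\label{eq:scales}
\begin{aligned}
 X_j&=h_j+\alpha\ell_j,&Y_j&=h_j+\beta\ell_j,&
 T_j&=Y_j+\gamma\ell_{j-1},\\
 W_j&=2h_j-a\ell_{j-1},&V_j&=2h_j-(1-\beta)\ell_{j-1},&
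 Z_j&=(2-\beta)\ell_j.
\end{aligned}
\end{equation}
These are negative logarithms of lengths. The point $x$ lies in
$\wh y_j+O(1)R_j$, where
\[
 R_j=[-e^{-X_j},e^{-X_j}]\times[-e^{-Y_j},e^{-Y_j}].
\]
For a typical line $L_{j-1}$, these rectangles lie in a strip of width
$e^{-T_j}$, and their centers have horizontal and vertical spacings
$e^{-W_j}$ and $e^{-V_j}$. The lines $L_j$ through $\wh y_j$ leave the
rectangle with spacing $e^{-Z_j}$. Note that $Y_j\le T_j\le X_j$ and
$W_j-T_j=V_j-Y_j$.

\subsection{Counting chains}

Choose a chain for each $x\in\cU$. By countable stability it suffices to
bound the dimensions of a subset $\cU_0$ on which $y_1$ and $\ell_1$ are
fixed. Call $(h_i,\ell_i)_{1\le i\le j}$ the \emph{$j$-record} of $x$. By
\eqref{eq:chain-growth}, a record with $\ell_j\le N$ has $j=O(\log N)$.
There are thus only $e^{O(\log^2N)}$ such records.

\begin{lemma}\label{lem:covers}
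Let $j\ge2$ and $\rho>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The points of $\cU_0$ with a given $j$-record can be covered by
\[
 \exp\bigl(2h_j-\eps S_{j-1}+(\rho-Y_j)^++(\rho-X_j)^++O(j)\bigr)
\]
squares of side $e^{-\rho}$.
\item If $\rho\ge X_{j-1}-4$, the points of $\cU_0$ with a given
$(j-1)$-record and with $T_j\ge\rho$ can be covered by
\[
 \exp\bigl(\rho+(1-\beta)\ell_{j-1}-\eps S_{j-1}+O(j)\bigr)
\]
squares of side $e^{-\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the record and a vector $y_i$ occurring with it. On
$y_i^\perp\cap\Z^3$ use the norm
\[
 \norm L=\max\{|b_1|e^{-(1-\beta)\ell_i},|b_2|e^{-a\ell_i}\}.
\]
The ball of radius $2$ contains the independent vectors $L_{i-1}$ and
$L_i$. By (F1) and Minkowski's second theorem, it contains
$O(e^{(1-\eps)\ell_i-h_i})$ lattice points. This bounds the number of
possible $L_i$. Each primitive $L$ in the ball has at least $1/\norm L$
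positive multiples in it. Hence we also have
\begin{equation}\label{eq:line-sum}
 \sum_{L\text{ primitive},\ \norm L\le2}\norm L^{-1}
 \ll e^{(1-\eps)\ell_i-h_i}.
\end{equation}

Next, $y_i\times y_{i+1}=mL_i$ with $m\ne0$, and (F3) and
\eqref{eq:chain-sizes} give $|m|\norm{L_i}\ll e^{h_{i+1}-\ell_i}$. The
pair $(L_i,m)$ determines $y_{i+1}$ modulo $\Z y_i$, leaving
$O(e^{h_{i+1}-h_i})$ choices. By \eqref{eq:line-sum}, $y_i$ has
$O(e^{2(h_{i+1}-h_i)-\eps\ell_i})$ possible successors. There are
therefore at most $\exp(2h_j-\eps S_{j-1}+O(j))$ possible $y_j$. Covering
each rectangle $\wh y_j+O(1)R_j$ proves (i).

For (ii), the same count gives at most
$\exp(h_{j-1}+\ell_{j-1}-\eps S_{j-1}+O(j))$ pairs $(y_{j-1},L_{j-1})$.
Put $\lambda=e^{X_{j-1}-\rho}\ll1$. Since
\[
 X_j-X_{j-1}\ge Y_j-Y_{j-1}=T_j-X_{j-1}\ge\rho-X_{j-1},
\]
we have $x\in\wh y_j+O(\lambda)R_{j-1}$. The point $\wh y_j$ lies on the
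segment of $L_{j-1}$ in $\wh y_{j-1}+O(1)R_{j-1}$. So, for each pair, the
possible $x$ are covered by $O(1/\lambda)$ translates of
$\lambda R_{j-1}$. Each translate needs $O(e^{\gamma\ell_{j-1}})$ squares,
for a total of $O(e^{\rho-Y_{j-1}})$ squares per pair.
\end{proof}

\subsection{Hausdorff dimension}

For fixed $0<c<2$, define
\begin{align*}
 F_1(\eta,\theta,u)&=c(\eta+\beta)+\gamma\min\{c,1\}-1-\eps u,\\
 F_2(\eta,\theta,u)&=c(\eta+\alpha-\gamma\theta)-\eta-a\theta-\eps u.
\end{align*}
Let $F_{1,j}$ and $F_{2,j}$ be their values at
\[
 \eta_j=h_j/\ell_j,\qquad\theta_j=1-\ell_{j-1}/\ell_j,\qquad
 u_j=S_j/\ell_j.
\]
Put $\rho_j=X_j$ if $c<1$ and $\rho_j=Y_j$ if $c\ge1$. Expanding the
definitions gives
\begin{align}
 2h_j-\eps S_{j-1}+(\rho_j-Y_j)-(2-c)\rho_j&=F_{1,j}\ell_j,
 \label{eq:cost1}\\
 T_j+(1-\beta)\ell_{j-1}-\eps S_{j-1}-(2-c)T_j&=F_{2,j}\ell_j.
 \label{eq:cost2}
\end{align}
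For $c<1$, the function $F_1$ increases with $\eta$ while $F_2$
decreases, and
\begin{align}
 (1-c)F_1+cF_2&=(1+\alpha)c-1-(a+\gamma c)c\theta-\eps u,
 \label{eq:average}\\
 F_2-F_1&=1-\eta-(a+\gamma c)\theta.\label{eq:difference}
\end{align}

\begin{proposition}\label{prop:upper-H}
We have $\dim_H\cU\le2-c_w(\sigma)$.
\end{proposition}

\begin{proof}
Let $0<c<c_w(\sigma)$. By compactness there is $\delta>0$ such that no
pair $(c,\theta)$ becomes admissible when $\delta$ is added to the left
sides of \eqref{eq:A} and \eqref{eq:B}.

Apply Lemma~\ref{lem:covers}(i) at $\rho_j$ and
Lemma~\ref{lem:covers}(ii) at $T_j$. By \eqref{eq:cost1} and
\eqref{eq:cost2}, the points with a given $j$-record have two covers whose
sums of $(2-c)$th powers of diameters are at most
$e^{F_{1,j}\ell_j+O(j)}$ and $e^{F_{2,j}\ell_j+O(j)}$. The series
$\sum_Ne^{-\delta N+O(\log^2N)}$ converges. Hence every $x\in\cU_0$
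outside an $\mathcal H^{2-c}$-null set satisfies
\begin{equation}\label{eq:survive}
 F_{1,j}\ge-\delta,\qquad F_{2,j}\ge-\delta
 \qquad\text{for all large }j.
\end{equation}

We show that no chain satisfies \eqref{eq:survive}. The sequence $(u_j)$
is bounded by \eqref{eq:chain-growth}. Pass to a subsequence along which
$u_j\le u_{j-1}+o(1)$ and $(\eta_j,\theta_j,u_j)\to(\eta,\theta,u)$. The
recursion $u_j=1+(1-\theta_j)u_{j-1}$ and \eqref{eq:chain-growth} give
\[
 u\ge1/\theta,\qquad\eta\le1-\eps-a\theta.
\]
Now $F_1\ge-\delta$ yields \eqref{eq:A} up to $\delta$. If $c<1$, then
\eqref{eq:average} yields \eqref{eq:B} up to $\delta$, with the same
$\theta$. This contradicts the choice of $\delta$.
\end{proof}

\subsection{Packing dimension}

\begin{proposition}\label{prop:upper-P}
The packing dimension of $\cU$ is at most the maximum in
Theorem~\ref{thm:packing}.
\end{proposition}

\begin{proof}
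Write that maximum as $1+\kappa$, so that $0\le\kappa<1$. We bound the
upper box dimension of $\cU_0$. Given a large $\rho$ and $x\in\cU_0$,
choose $j\ge2$ with $Z_{j-1}<\rho\le Z_j$. Then $\rho\ge X_{j-1}-4$, and
\[
 D:=(1-\beta-\eps)\ell_{j-1}\le\kappa Z_{j-1}\le\kappa\rho.
\]
Each record used below has entries $O(\rho)$. It is therefore enough to
cover the points with one record by $e^{(1+\kappa)\rho+o(\rho)}$ squares
of side $e^{-\rho}$. We give the logarithm of the number of squares, up to
$O(j)$.

If $\rho\le T_j$, Lemma~\ref{lem:covers}(ii) gives $\rho+D$, using only
the $(j-1)$-record. If $\rho\ge X_j$, Lemma~\ref{lem:covers}(i) gives at
most $2\rho-\sigma\ell_j\le(2-\sigma/(2-\beta))\rho$.

Suppose that $T_j<\rho<X_j$. Use either cover (i), or cover (ii) at scale
$T_j$ subdivided into smaller squares. The better of the two gives at most
\[
 \rho+D+\min\{\rho,W_j\}-T_j.
\]
Since $0\le\kappa\le1$, it suffices to prove
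$D+W_j-T_j\le\kappa W_j+O(1)$. Put $h=h_j$ and $\ell=\ell_{j-1}$. The left
side is $h-\eps\ell-\beta\ell_j$, so by \eqref{eq:chain-growth} we need
\[
 h-\eps\ell-\frac\beta{1-\beta}(h-a\ell)\le\kappa(2h-a\ell)
 \qquad(0\le\ell\le h).
\]
Both sides are linear. At $\ell=0$ the inequality is
$\kappa\ge1-1/(2-2\beta)$. At $\ell=h$ it follows from
\[
 1-\eps-\frac{\alpha\beta}{1-\beta}\le1-\eps-\beta
 \le\kappa(2-\beta)\le\kappa(1+\alpha).\qedhere
\]
\end{proof}

\section{The point--line construction}

We now build many chains with a prescribed record. Fix $0<\theta<1$ and
$\eta$ with
\begin{equation}\label{eq:eta-range}
 1-\theta\le\eta\le1-\eps-a\theta.
\end{equation}
Put
\[
 \ell_j=(1-\theta)^{-j}\ell_0,\qquad h_j=\eta\ell_j,\qquad
 Q_j=e^{\ell_j},\qquad H_j=e^{h_j},
\]
where $\ell_0$ is so large that $H_{j+1}\ge4H_j$ for all $j$. Condition
\eqref{eq:eta-range} says that
$\ell_{j-1}\le h_j\le a\ell_{j-1}+(1-\beta)\ell_j$. In the notation
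\eqref{eq:scales}, it implies
\begin{equation}\label{eq:order}
 Y_{j-1}\le V_j\le W_j\le X_j\le Z_j\le T_{j+1}.
\end{equation}
In this section constants may also depend on $\theta,\eta,\ell_0$. At
level $j$ we write $f\lesssim g$ for $f\le e^{O(j)}g$, and $f\approx g$
for the two-sided bound. Note that $\ell_j\approx1$ and
$e^{O(j)}=Q_j^{o(1)}$.

\subsection{Construction of the tree}

Put $A_j=4^jQ_j^{1-\beta}$ and $B_j=4^jQ_j^{a}$. We choose primitive
vectors $L_0,y_1,L_1,y_2,\dots$, each orthogonal to the next, with
\begin{equation}\label{eq:tree-sizes}
 H_j/2<q(y_j)\le H_j,\qquad B_j/2<b_2(L_j)\le B_j,\qquad b_1(L_j)>0.
\end{equation}
Start with $L_0=(1,\lfloor B_0\rfloor,0)$ and
$y_1=(\lfloor B_0\rfloor,-1,\lfloor H_1\rfloor)$.

Given $L_{j-1}$ and $y_j$, use (F2) to choose $L^\sharp\in\Z^3$ with
$L^\sharp\times L_{j-1}=y_j$. The choices for $L_j$ are the vectors
\[
 L_j=mL^\sharp+nL_{j-1},\qquad m\text{ prime},\quad
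 1<\frac{mH_j}{A_jB_{j-1}}\le2,\quad m\nmid n,
\]
with $B_j/2<b_2(L_j)\le B_j$. The third coordinate of
$L_j\times L_{j-1}=my_j$ gives
\[
 \frac{b_1(L_j)}{b_2(L_j)}-\frac{b_1(L_{j-1})}{b_2(L_{j-1})}
 =\frac{m\,q(y_j)}{b_2(L_{j-1})b_2(L_j)}
 \in\bigl[\tfrac12Q_j^\gamma,\,8Q_j^\gamma\bigr].
\]
By induction, $b_1(L_j)>0$ and $b_1(L_j)\approx Q_j^{1-\beta}$.

Given $y_j$ and $L_j$, choose $y^\sharp\in\Z^3$ with
$y_j\times y^\sharp=L_j$. The choices for $y_{j+1}$ are the vectors
\[
 y_{j+1}=my^\sharp+ny_j,\qquad m\text{ prime},\quad
 1<\frac{mQ_j}{H_{j+1}}\le2,\quad m\nmid n,
\]
with $H_{j+1}/2<q(y_{j+1})\le H_{j+1}$. Since $y_j\times y_{j+1}=mL_j$,
(F3) gives
\begin{equation}\label{eq:displacement}
 |\wh y_{j+1,1}-\wh y_{j,1}|\approx e^{-X_j},\qquad
 |\wh y_{j+1,2}-\wh y_{j,2}|\approx e^{-Y_j}.
\end{equation}
All the chosen vectors are primitive, because $\gcd(m,n)=1$.

\begin{lemma}\label{lem:children}
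At each step there is at least one choice. There are
$\gtrsim e^{Z_j-X_j}$ choices for $L_j$ and $\gtrsim e^{V_{j+1}-Y_j}$
choices for $y_{j+1}$.
\end{lemma}

\begin{proof}
In both steps $m$ ranges over the primes in an interval $(M,2M]$, and
$M\ge1$ by \eqref{eq:eta-range}. By Bertrand's postulate and Chebyshev's
bound there are $\gg M/\log(2M)\gtrsim M$ of them. For each $m$, the size
condition on $n$ allows at least $\lfloor B_j/(2B_{j-1})\rfloor\ge2$,
respectively $\lfloor H_{j+1}/(2H_j)\rfloor\ge2$, consecutive integers. At
least a third of these are not divisible by $m$. The totals are
$\gtrsim A_jB_j/H_j$ and $\gtrsim H_{j+1}^2/(H_jQ_j)$, as claimed.
\end{proof}

The finite sequences of choices form a tree. By \eqref{eq:displacement},
each infinite branch has a limit $x=\lim\wh y_j$, with
\begin{equation}\label{eq:limit}
 |x_1-\wh y_{j,1}|\lesssim e^{-X_j},\qquad
 |x_2-\wh y_{j,2}|\lesssim e^{-Y_j}.
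\end{equation}
For large $j$ the second bound is two-sided. Let $F=F(\theta,\eta)$ be
the compact set of these limits.

\subsection{The exponent of a limit point}

\begin{lemma}\label{lem:exact}
We have $F\subseteq E^=_w(\sigma)$.
\end{lemma}

\begin{proof}
Let $x\in F$. If $L(x)=0$ for a line $L$, then the integers $L\cdot y_j$
tend to zero. Hence $L_j=\pm L$ for all large $j$, although consecutive
lines are distinct. So $x$ is totally irrational.

For $H_j\le Q\le Q_j$, the vector $y_j$ shows that
$\Delta_x(Q)\lesssim Q^{-\sigma}$. Let $Q_j\le Q\le H_{j+1}$, and write
$z=\wh y_{j+1}$ and $L_j=(b_1,b_2,b_3)$. The map
$(p,q)\mapsto(q,qz_2-p_2)$ sends $L_j^\perp\cap\Z^3$ to a lattice of
covolume $b_1$. Minkowski's theorem and $L_j(z)=0$ give a nonzero
$(p,q)\in L_j^\perp\cap\Z^3$ with $0\le q\le Q$ and
\[
 |qz_2-p_2|\le b_1/Q\lesssim Q^{-\beta},\qquad
 |qz_1-p_1|\le b_2/Q\lesssim Q^{-\alpha}.
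\]
For large $j$ these bounds force $q\ne0$. Replacing $z$ by $x$ adds errors
$\lesssim Q_{j+1}^{-\alpha_i}$. Thus $\om_w(x)\ge\sigma$.

Conversely, fix $0<\delta<1$ and a large $j$. Suppose that $v=(p,q)$
satisfies
\[
 1\le q\le Q_j^{1-\delta},\qquad
 |qx_i-p_i|\le Q_j^{-(1+\delta)\alpha_i}.
\]
By \eqref{eq:limit} at level $j+1$, we have
$|L_j(x)|\lesssim H_{j+1}^{-1}Q_j^{-\eps}$. Hence
$|L_j\cdot v|\lesssim Q_j^{-\eps}$, and so $L_j\cdot v=0$. Then
$v\times y_j$ is an integer multiple of $L_j$. Its first coordinate is
$\lesssim Q_j^{1-\beta-\delta\beta}$ in absolute value, which is smaller
than $b_1(L_j)$. So $v$ is a multiple of $y_j$. But then
$|qx_2-p_2|\gtrsim Q_j^{-\beta}$, a contradiction. Hence
$\om_w(x)\le\sigma(1+\delta)/(1-\delta)$ for every $\delta$.
\end{proof}

\subsection{The measure of a square}

Make every choice uniformly at random, and let $\mu$ be the distribution
of the limit point. For $j\ge2$ consider the intervals
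\begin{equation}\label{eq:intervals}
 I_j=[Y_{j-1},\min\{Y_j,V_j\}],\qquad J_j=[T_j,W_j],\qquad
 K_j=[X_j,Z_j],
\end{equation}
where $J_j$ is empty if $V_j<Y_j$. Write $|I|_\rho$ for the length of
$I\cap[0,\rho]$, and put
\[
 G(\rho)=\sum_{j\ge2}\bigl(|I_j|_\rho+|J_j|_\rho+|K_j|_\rho\bigr).
\]

\begin{lemma}\label{lem:square}
Every square of side $r=e^{-\rho}$ has $\mu$-measure at most
$e^{-G(\rho)+o(\rho)}$. Consequently,
\[
 \dim_HF\ge\liminf_{\rho\to\infty}\frac{G(\rho)}\rho,\qquad
 \dim_PF\ge\limsup_{\rho\to\infty}\frac{G(\rho)}\rho.
\]
\end{lemma}

\begin{proof}
Call a choice \emph{relevant} if some branch through it has its limit in
the square. We bound the proportion of relevant choices at each step,
whatever the earlier choices were.

Consider two relevant choices for $L_j$. Let $t,t'\approx Q_j^{-\gamma}$
be their ratios $b_2/b_1$, and let $z,z'$ be relevant points
$\wh y_{j+1}$ on them. We have
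$z_1-\wh y_{j,1}=-t(z_2-\wh y_{j,2})$, and likewise for $z'$. Subtracting
and using \eqref{eq:limit} and \eqref{eq:order}, we get
\[
 |t-t'|\,|z_2-\wh y_{j,2}|\le|z_1-z_1'|+t'|z_2-z_2'|
 \lesssim r+e^{-T_{j+1}}\le r+e^{-Z_j}.
\]
Here $|z_2-\wh y_{j,2}|\approx e^{-Y_j}$. For distinct choices, (F2) gives
$|t-t'|\gtrsim H_jQ_j^{-2(1-\beta)}=e^{Y_j-Z_j}$. So there are
$\lesssim1+re^{Z_j}$ relevant choices. By Lemma~\ref{lem:children}, their
proportion is
\[
 \lesssim\min\{1,e^{X_j}(e^{-Z_j}+r)\}\ll e^{-|K_j|_\rho}.
\]

Now consider two relevant choices for $\wh y_j$ on $L_{j-1}$. Their second
coordinates differ by $\lesssim r+e^{-Y_j}$. Their first coordinates
differ by $\lesssim r+e^{-X_j}$, so the slope of $L_{j-1}$ shows that the
second coordinates also differ by
\[
 \lesssim Q_{j-1}^\gamma(r+e^{-X_j})\le Q_{j-1}^\gamma r+e^{-V_j}.
\]
The last step uses $W_j\le X_j$. By (F2) and (F3), distinct choices have
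second coordinates at distance $\gtrsim e^{-V_j}$. The relevant proportion
is therefore
\[
 \lesssim\min\Bigl\{1,\ e^{Y_{j-1}}\bigl(e^{-V_j}
 +\min\{r+e^{-Y_j},Q_{j-1}^\gamma r\}\bigr)\Bigr\}
 \ll e^{-|I_j|_\rho-|J_j|_\rho}.
\]
For the last inequality, note that the inner minimum is comparable to
$e^{-\min\{\rho,Y_j\}}$ when $\rho\le T_j$, and to
$e^{-Y_j-(\rho-T_j)}$ when $\rho\ge T_j$.

Only $O(\log\rho)$ levels contribute to $G(\rho)$. Multiplying the bounds
at these levels gives $e^{-G(\rho)+O(\log^2\rho)}$. The dimension
estimates follow from the resulting bounds on the lower and upper local
dimensions of $\mu$ \cite[Proposition~2.3]{Falconer}.
\end{proof}

\subsection{Dimensions of the limit set}

\begin{proposition}\label{prop:lower-H}
Let $(c,\theta)$ be an admissible pair with $c<2$ as in
Lemma~\ref{lem:parameters}. Then $\dim_HF(\theta,\eta)\ge2-c$ for some
$\eta$ satisfying \eqref{eq:eta-range}.
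\end{proposition}

\begin{proof}
Take
\[
 \eta=\begin{cases}
 1-a\theta-\max\{\eps,\gamma c\theta\},&c<1,\\
 1-a\theta-\eps,&c\ge1.
 \end{cases}
\]
If $\gamma\theta\ge\eps$, then $\eta\ge1-(1-\beta)\theta$. Otherwise
$\eta=1-a\theta-\eps\ge1-\theta$ by \eqref{eq:long-step}. So
\eqref{eq:eta-range} holds. By \eqref{eq:A} or \eqref{eq:combined}, we have
$F_1(\eta,\theta,1/\theta)\ge0$. If $c<1$, then also
$F_2(\eta,\theta,1/\theta)\ge0$ by \eqref{eq:difference}. Since
$S_j=\ell_j/\theta+O(1)$, the expression \eqref{eq:cost1} is bounded below,
and so is \eqref{eq:cost2} when $c<1$.

By Lemma~\ref{lem:square}, it suffices to show that $G(\rho)-(2-c)\rho$ is
bounded below. The intervals $I_i,J_i$ with $i\le j$ and $K_i$ with $i<j$
have total length
\[
 N_j=\sum_{2\le i\le j}(V_i-Y_{i-1})+\sum_{2\le i<j}(Z_i-X_i)
 =2h_j-\eps S_{j-1}+O(1).
\]
Also $V_j-Y_j=(\eta-1+(1-\beta)\theta)\ell_j$.

\emph{Case 1: $\gamma\theta\ge\eps$.} Then $V_j\ge Y_j$, so the $I_j$ tile
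a half-line and $G(\rho)\ge\rho-O(1)$. This suffices if $c\ge1$. Let
$c<1$. By \eqref{eq:order}, the intervals $J_2,K_2,J_3,K_3,\dots$ have
disjoint interiors and occur in this order. The slope of $G$ is $2$ on them
and $1$ between them. We therefore need only check their left endpoints,
where
\begin{align*}
 G(X_j)&=N_j+X_j-Y_j,\\
 G(T_j)&=N_j+T_j-V_j=T_j+(1-\beta)\ell_{j-1}-\eps S_{j-1}+O(1).
\end{align*}
The required bounds are those for \eqref{eq:cost1} and \eqref{eq:cost2}.

\emph{Case 2: $\gamma\theta<\eps$.} Then $V_j<Y_j$, and
\eqref{eq:long-step} gives
\[
 V_j-Z_{j-1}=\bigl((1+2\gamma)\theta-\gamma-\eps\bigr)\ell_j\ge0.
\]
Thus $V_j<Y_j\le X_j\le Z_j\le V_{j+1}$, and the slopes of $G$ on the four
intervals between these points are $0,1,2,1$. On $[V_j,V_{j+1}]$, the
minimum of $G(\rho)-(2-c)\rho$ is attained at $\rho_j$. There
$G(\rho_j)=N_j+\rho_j-Y_j$, and \eqref{eq:cost1} finishes the proof.
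\end{proof}

\begin{proposition}\label{prop:lower-P}
The supremum of $\dim_PF(\theta,\eta)$ is at least the maximum in
Theorem~\ref{thm:packing}.
\end{proposition}

\begin{proof}
Take $\eta=1-\eps-a\theta$ and let $\theta\uparrow1$. This is allowed in
\eqref{eq:eta-range}, because $\eps<\alpha$. After division by $\ell_j$,
the scales do not depend on $j$ and have the limits
\[
 Y_{j-1}\to0,\quad Y_j\to1,\quad V_j,W_j\to2-2\beta,\quad
 X_j\to1+\gamma,\quad Y_{j+1},V_{j+1}\to\infty.
\]
The intervals $I_j,J_j$ lie to the left of $W_j$ and have total length
$V_j-Y_{j-1}$. Counting them together with $I_{j+1}$ and $K_j$, we obtain
\begin{align*}
 \frac{G(W_j)}{W_j}&\ge\frac{(2-2\beta)+(1-2\beta)^+}{2-2\beta}-o(1),\\
 \frac{G(Z_j)}{Z_j}&\ge\frac{(2-2\beta)+(1-\beta)+a}{2-\beta}-o(1).
\end{align*}
The main terms are $\max\{1,2-1/(2-2\beta)\}$ and $2-\sigma/(2-\beta)$.
Now apply Lemma~\ref{lem:square}.
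\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:packing}]
For $1<\sigma'<\sigma$, the set $E_w(\sigma)$ is contained in the set
$\cU$ formed with $\sigma'$. Apply Propositions~\ref{prop:upper-H}
and~\ref{prop:upper-P} and let $\sigma'\uparrow\sigma$. Both formulas are
continuous, so this gives the upper bounds for $E_w(\sigma)$. By
Lemma~\ref{lem:exact}, its subset $E^=_w(\sigma)$ contains every
$F(\theta,\eta)$. Lemma~\ref{lem:parameters} and
Propositions~\ref{prop:lower-H} and~\ref{prop:lower-P} give the matching
lower bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
The set $\UA_w(\Phi)$ contains $E_w(\sigma')$ for all $\sigma'>\sigma$. It
also contains the line $x_1=0$, on which $\om_w\ge1/w_2>\sigma$. If
$\sigma>1$, it lies in the union of $E_w(\sigma)$ and the rational lines,
and we conclude by continuity of $c_w$. If $\sigma=1$, it lies in
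$\Sing_w(2)$, so \eqref{eq:LSST} gives the upper bound. The choice
$\theta=\sqrt{\sigma'-1}$ shows that
$c_w(\sigma')\le(1+w_1)^{-1}+O(\sqrt{\sigma'-1})$, which gives the lower
bound.
\end{proof}

\section{Linear forms}

For $0<\alpha,\beta<1$ with $\eps=\alpha+\beta-1>0$, consider the systems
\begin{align}
 1\le q&\le CQ,&|qx_1-p_1|&\le CQ^{-\alpha},&|qx_2-p_2|&\le CQ^{-\beta},
 \label{eq:primal}\\
 |L(x)|&\le CQ^{-1},&|b_1(L)|&\le CQ^{1-\beta},&|b_2(L)|&\le CQ^{1-\alpha},
 \label{eq:dual}
\end{align}
in an integer vector $(p,q)$ and a line $L$, respectively. For
$\alpha=\beta$, the next lemma gives Jarn\'ik's identity \cite{Jarnik}.

\begin{lemma}\label{lem:jarnik}
Let $x$ be totally irrational. If one system is solvable for all large $Q$
with $C=1$, then the other is solvable for all large $Q$ with some fixed
$C$.
\end{lemma}

\begin{proof}
Assume \eqref{eq:primal}, and let $q_n\le Q<q_{n+1}$ in the notation of
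\eqref{eq:best}. On the rectangle $|b_1|\le2Q^{1-\beta}$,
$|b_2|\le2Q^{1-\alpha}$, the linear form $(b_1,b_2)\cdot(x-\wh v_n)$ is at
most $4Q^{-\eps}/q_n$ in absolute value. For lines through $\wh v_n$ this
form equals $L(x)$. If $q_n\ge Q^{1-\eps}$, the line through
$\wh v_{n-1}$ and $\wh v_n$ solves \eqref{eq:dual}, by
\eqref{eq:best-line}. Otherwise, the part of the rectangle where the form
is at most $1/Q$ in absolute value has area $\gg q_n$. Then (F1) and
Minkowski's theorem give a solution.

Now assume \eqref{eq:dual}. Give $L$ the height
$\max\{|b_1|^{1/(1-\beta)},|b_2|^{1/(1-\alpha)}\}$. Let $L$ minimize
$|L(x)|$ among lines of height at most $Q$. Let $L'$ have the least height
$Q'$ among lines with $|L'(x)|<|L(x)|$. Then $Q'>Q$ and $|L(x)|\le1/Q'$.

If $Q'^{\,1-\eps}\le Q$, take $(p,q)=L\times L'$. It satisfies
$|q|\le2Q$ and
\[
 |qx_1-p_1|=|b_2(L')L(x)-b_2(L)L'(x)|\le2Q^{-\alpha},
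\]
and similarly $|qx_2-p_2|\le2Q^{-\beta}$. Otherwise
$|L(x)|\le Q^{-1-\eps}$. The lattice
$\diag(Q^\alpha,Q^\beta,Q^{-1})u_x\Z^3$ has covolume $Q^\eps$. Its dual
contains $(b_1Q^{-\alpha},b_2Q^{-\beta},QL(x))$, of length $O(Q^{-\eps})$.
The sublattice orthogonal to this vector has covolume $O(1)$ and so
contains a nonzero vector of length $O(1)$. In both cases $q\ne0$ for
large $Q$, and we obtain \eqref{eq:primal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
Put $(\alpha,\beta)=\sigma w'$, so that $(1-\beta,1-\alpha)=w/\tau$. We
have $\om_{w'}(x)\ge\sigma$ exactly when \eqref{eq:primal} is eventually
solvable for all nearby pairs with both entries smaller than
$(\alpha,\beta)$. We have $\om_{w'}(x)>\sigma$ exactly when it is
eventually solvable for some pair with both entries larger. The same
statements relate $\om^*_w(x)$, $\tau$, and \eqref{eq:dual}. None of them
depends on $C$, so Lemma~\ref{lem:jarnik} applies.
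\end{proof}

\section{Higher dimensions}

This section proves Theorem~\ref{thm:higher}. Let $\eps>0$ be small in
terms of $w$, and put $\sigma=1+\eps$ and $\alpha_i=\sigma w_i$. We write
$\wh v=p/q$ for $v=(p,q)\in\Z^{d+1}$, and $\lambda_i$ for successive
minima. We use Minkowski's theorems and Mahler's relation
$\lambda_i(\Gamma)\lambda_{d+1-i}(\Gamma^*)\asymp1$ for lattices
$\Gamma\subset\R^d$ \cite[Chapter~VIII]{Cassels}.

\subsection{The upper bound}

As in \cite{CC,YangZhu}, we follow best approximations along rational
hyperplanes chosen from their Farey lattices. We divide time into blocks,
each of which saves an exponential factor in the count. Two coverings then
show that the blocks are short, so that the savings accumulate.

Let $x$ lie on no rational hyperplane and satisfy
$\Delta_x(Q)\le Q^{-\sigma}$ for large $Q$. All times $t$ below are large
integers. Put $D_t=\diag(e^{\alpha_1t},\dots,e^{\alpha_dt})$. Let
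$v(t)=(p(t),q(t))$ have the least $q\ge1$ subject to
$\norm{D_t(qx-p)}_\infty\le1$. It is primitive, $q(t)\le e^t$, and
\[
 x\in B(t):=\wh v(t)+q(t)^{-1}D_t^{-1}[-1,1]^d.
\]
The lattice $\Gamma_t=D_t(\Z^d+\Z\wh v(t))$ has covolume
$e^{\sigma t}/q(t)\ge e^{\eps t}$. It is the image of $\Z^{d+1}$ under
$\pi_t(p,q)=D_t(q\wh v(t)-p)$. Every element has a preimage with
$|q|\le q(t)/2$, so minimality of $q(t)$ gives
$\lambda_1(\Gamma_t)\ge1/2$. Moreover,
\begin{equation}\label{eq:projection}
 \norm{\pi_t(v(t'))}\ll1+q(t')/q(t)\qquad(t'\ge t-1).
\end{equation}

Choose, by a fixed rule, a shortest nonzero vector $D_t^{-1}b$ of
$\Gamma_t^*$. Its length $m(t)$ satisfies $m(t)\ll e^{-\eps t/d}$. Let
$P(t)$ be the rational hyperplane through $\wh v(t)$ with normal $b$. The
sublattice of $\Gamma_t$ orthogonal to $D_t^{-1}b$ has covolume
\[
 \kappa(t)=e^{\sigma t}m(t)/q(t)\gg1.
\]
Since the dual pairing is integral,
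\begin{equation}\label{eq:incidence}
 m(t)\norm{\pi_t(v)}<1\quad\Longrightarrow\quad\wh v\in P(t).
\end{equation}
Put $\delta=\eps/(4d)$, and call $t$ \emph{sparse} if
$\kappa(t)\ge e^{2\delta t}$.

\begin{lemma}\label{lem:farey}
The following hold for large $t$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $q(t)\kappa(t)$ is nondecreasing.
\item If $t$ is not sparse, then $\wh v(t+1)\in P(t)$. If $t+1$ is not
sparse either, then $P(t+1)=P(t)$.
\item Given $t$, $v(t)$, and $R\ge1$, consider the possible later vectors
$v(t')$ with $q(t')\asymp Rq(t)$. There are
$O(R^d(\kappa(t)^{-1}+R^{-1}))$ of them on $P(t)$, and
$O(R^{d+1}q(t)e^{-\sigma t})$ off $P(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:projection} and \eqref{eq:incidence}, $\wh v(t)\in P(t+1)$.
Hence $m(t)\le e^{\alpha_1}m(t+1)$, which gives (i).

If $t$ is not sparse, then
$m(t)q(t+1)/q(t)\le e^{1-\eps t}\kappa(t)=o(1)$, so
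$\wh v(t+1)\in P(t)$. If in addition $P(t+1)\ne P(t)$, their normals give
two independent vectors of $\Gamma_{t+1}^*$ of length
$O(e^{-4\delta t})$. Then
$\kappa(t+1)\gg\lambda_{d-1}(\Gamma_{t+1})\gg e^{4\delta t}$, so $t+1$ is
sparse. This proves (ii).

In (iii), the projection $\pi_t(v(t'))$ has length $O(R)$, and each
projection has $O(R)$ preimages of the given size. A lattice has
$\ll\prod_i(1+R/\lambda_i)$ points of length $O(R)$. For the orthogonal
sublattice this is $\ll R^{d-1}/\kappa(t)+R^{d-2}$. If some vector lies off
$P(t)$, then $R\gg1/m(t)\gg\lambda_d(\Gamma_t)$. In that case $\Gamma_t$
has $O(R^dq(t)e^{-\sigma t})$ points of length $O(R)$.
\end{proof}

Starting from a large $t_1$, let $s_j$ be the first sparse time with
$s_j\ge t_j$. It exists by (ii), since $x\notin P(t_j)$. Let $t_{j+1}$ be
the first time with $q(t_{j+1})>e^{\delta s_j}q(s_j)$. By (ii),
\eqref{eq:incidence}, and (i), respectively,
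\begin{equation}\label{eq:block}
 \wh v(s_j)\in P(t_j),\qquad\wh v(t_{j+1}-1)\in P(s_j),\qquad
 \kappa(t_{j+1}-1)\ge e^{\delta s_j}.
\end{equation}
Call $t_j,s_j,t_{j+1}-1$ the \emph{marked times} of block $j$. The record
up to a marked time $t$ lists the marked times so far and the values of
$\lceil\log q\rceil$ at them. Since
$\log q(t_{j+1})\ge(1+\delta)\log q(t_j)$, we have $j=O_\eps(\log t)$, and
there are $e^{o(t)}$ records ending at $t$. By countable stability, we may
fix $t_1$ and $v(t_1)$.

Fix a record, and let $R_1,R_2,R_3$ be the successive ratios of $q$ at the
times $t_j,s_j,t_{j+1}-1,t_{j+1}$. The record determines them up to
constants, and $R_2\le e^{\delta s_j}<R_2R_3$. By (iii) and
\eqref{eq:block}, the numbers of choices in these three steps are
\[
 O(R_1^d),\qquad O(R_2^{d-1}),\qquad
 O\bigl(R_3^d(e^{-\delta s_j}+R_3^{-1})\bigr).
\]
In the third step, the vectors off the hyperplane are absorbed using
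$q(t_{j+1})\le e^{t_{j+1}}$. The product is
$O((R_1R_2R_3)^de^{-\delta s_j})$. So, at a marked time $t$ of block $j$,
each record admits at most
\begin{equation}\label{eq:block-count}
 q(t)^de^{-\Sigma_j+o(t)},\qquad\Sigma_j=\delta(s_1+\dots+s_{j-1}),
\end{equation}
vectors $v(t)$.

\begin{proof}[Proof of the upper bound for the dimension in
Theorem~\ref{thm:higher}]
Put $\zeta=\zeta_0\sqrt\eps$, where $\zeta_0=\zeta_0(w)\le1$ will be chosen
below, and put $c=(1+\zeta)/(1+w_1)$. For small $\eps$ we have
$\delta\le\zeta$, and $1-c$ is bounded below in terms of $w$. Cover each
box $B(t)$ by cubes of its shortest side. By \eqref{eq:block-count} and
$c(1+\alpha_1)-\sigma\le\zeta$, the sum of the $(d-c)$th powers of the
diameters, for one record, is at most
\begin{equation}\label{eq:block-cost}
 \exp\bigl(\zeta t-\Sigma_j-c(t-\log q(t))+o(t)\bigr).
\end{equation}
Hence, outside an $\mathcal H^{d-c}$-null set, all large marked times
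satisfy
\begin{equation}\label{eq:budget}
 \Sigma_j+c(t-\log q(t))\le2\zeta t.
\end{equation}

Next put $\lambda=\exp(-2\zeta t_j/(1-c))$, and suppose that
$e^{-\alpha_d(s_j-t_j)}\le\lambda$. Then $B(s_j)$ lies in a translate of
$\lambda B(t_j)$ centered on $P(t_j)$. For given $v(t_j)$, all such $x$ are
covered by $O(\lambda^{1-d})$ translates of $\lambda B(t_j)$. This cover
depends only on the data up to $t_j$. It multiplies
\eqref{eq:block-cost} at $t=t_j$ by
$O(\lambda^{1-c})=O(e^{-2\zeta t_j})$. Outside another null set, we
therefore have $s_j\le(1+O(\zeta))t_j$ for large $j$.

Applying \eqref{eq:budget} at $t_{j+1}-1$ gives
\[
 (1-2\zeta/c)(t_{j+1}-1)\le\log q(t_{j+1}-1)\le(1+\delta)s_j.
\]
Thus $t_{j+1}-t_j\le C_1\zeta t_j$ for large $j$, with $C_1=C_1(w)$.
Summing, and using \eqref{eq:budget} at $t_j$, we get
\[
 t_j-O_x(1)\le C_1\zeta\,\Sigma_j/\delta\le8dC_1\zeta_0^2\,t_j.
\]
This is impossible when $8dC_1\zeta_0^2<1$. So the vectors considered here
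have dimension at most $d-c$, as do the rational hyperplanes. Applying this
with $\eps/2$ in place of $\eps$ covers all $x$ with $\om_w(x)\ge1+\eps$.
\end{proof}

\subsection{The lower bound}

Following an idea of \cite{LSST,KimPark}, we control a lattice rescaled to
the shape of the next step. In place of lattice-point counting we use the
quantitative nondivergence theorem of Kleinbock and Margulis \cite{KM}, in
the following special case of \cite[Theorem~2.2]{Kleinbock}. First minima
are now taken in the sup norm.

\begin{lemma}[\cite{Kleinbock}]\label{lem:KM}
There is $c_d>0$ with the following property. Let
$g\in\operatorname{SL}_{d+1}(\R)$, let $B\subset\R^d$ be a box, and let
$0<\varrho\le1$. Suppose that
$\sup_{x\in B}\norm{gu_x(v_1\wedge\dots\wedge v_m)}\ge\varrho^m$ for all
$m$ and all independent $v_1,\dots,v_m\in\Z^{d+1}$. Then
$\lambda_1(gu_x\Z^{d+1})\ge c_d\varrho$ on at least half of $B$.
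\end{lemma}

Put $k=1+\sqrt\eps$, $\ell_j=k^j$, $Q_j=e^{\ell_j}$, and
$\eps'=\eps/(d-1)$. Define
\[
 r_{j,1}=Q_j^{-1}Q_{j+1}^{1-\alpha_1},\qquad
 r_{j,i}=Q_{j+1}^{\eps'-\alpha_i}\quad(i\ge2),\qquad
 g_j=\diag(r_{j,1},\dots,r_{j,d},Q_j)^{-1}.
\]
Then $\det g_j=1$ and
$g_{j+1}g_j^{-1}=\diag(e^{\tau_1},\dots,e^{\tau_d},Q_j/Q_{j+1})$. For
small $\eps$,
\begin{equation}\label{eq:tau}
\begin{gathered}
 \tau_1=(1-k+k\alpha_1)(k-1)\ell_j\ge0,\qquad
 \textstyle\sum_i\tau_i=\ell_{j+1}-\ell_j,\\
 \tau_i=(\alpha_i-\eps')(k-1)\ell_{j+1}\ge\eps'\ell_{j+1}\quad(i\ge2).
\end{gathered}
\end{equation}
Let $\mathcal C_j$ and $\mathcal R_j$ be the centered boxes with half-sides
$r_{j,i}/Q_j$ and $Q_j^{-1}Q_{j+1}^{-\alpha_i}$, respectively. They satisfy
$\mathcal C_{j+1}\subset\mathcal R_j\subset\mathcal C_j$. Fix a large
constant $K$. Call a rational point $y$ \emph{$j$-good} if its denominator
is at most $K^{dj}Q_j$ and $\lambda_1(g_ju_y\Z^{d+1})\ge K^{-j}$. The origin
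is $1$-good.

\begin{lemma}\label{lem:good}
If $y$ is $j$-good, then for at least half of the points
$x\in y+\mathcal R_j$, the box $x+\mathcal C_{j+1}$ contains a
$(j+1)$-good point.
\end{lemma}

\begin{proof}
We have $g_{j+1}u_x=(g_{j+1}g_j^{-1})u_\xi\,g_ju_y$, where $\xi$ ranges over
the box
\[
 |\xi_1|\le Q_j/Q_{j+1},\qquad|\xi_i|\le Q_{j+1}^{-\eps'}\quad(i\ge2).
\]
Let $\omega=g_ju_y(v_1\wedge\dots\wedge v_m)$ for independent integer
vectors, with $m\le d$. By Minkowski's theorem, $\omega$ has a coordinate
of size $M\gg K^{-jm}$. We claim that
$\sup_\xi\norm{g_{j+1}g_j^{-1}u_\xi\omega}\ge M$.

If that coordinate belongs to $e_I$ with $I\subseteq\{1,\dots,d\}$, take
$\xi=0$. Otherwise it belongs to $e_I\wedge e_{d+1}$ with $|I|<d$. For each
$i\le d$ outside $I$, the $e_{I\cup\{i\}}$-coordinate of $u_\xi\omega$ is
affine in $\xi$, and the coefficient of $\xi_i$ is $\pm M$. The matrix
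$g_{j+1}g_j^{-1}$ multiplies this coordinate by
$\exp\sum_{l\in I\cup\{i\}}\tau_l$. If we can choose $i\ge2$, the factor is
at least $Q_{j+1}^{\eps'}$ by \eqref{eq:tau}. If not, then
$I=\{2,\dots,d\}$, and the factor for $i=1$ is $Q_{j+1}/Q_j$. This proves
the claim. For $m=d+1$ the norm is at least $1$.

By Lemma~\ref{lem:KM}, if $K$ is large in terms of $d$, then
$\lambda_1(g_{j+1}u_x\Z^{d+1})\ge2K^{-j-1}$ for half of the points $x$. For
such $x$, Minkowski's theorem gives a nonzero vector $g_{j+1}u_x(p,q)$ whose
first $d$ coordinates are at most $K^{-j-1}$ and whose last is at most
$K^{d(j+1)}$ in absolute value. The last must then be at least $2K^{-j-1}$
in absolute value. Hence $z=p/q$ lies in $x+\frac12\mathcal C_{j+1}$.
Replacing $x$ by $z$ changes the first minimum by a factor of at most
$3/2$, so $z$ is $(j+1)$-good.
\end{proof}

\begin{proof}[Proof of the lower bound for the dimension in
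Theorem~\ref{thm:higher}]
For each $j$-good $y$, choose a maximal set of points $x$ as in
Lemma~\ref{lem:good} whose pairwise differences lie outside
$\mathcal C_{j+1}$. It has $\gg\vol\mathcal R_j/\vol\mathcal C_{j+1}$
elements. To each of them attach one child of $y$, namely a $(j+1)$-good
point of $x+\mathcal C_{j+1}$. This defines a tree rooted at the origin.

The limit of a branch $(y_j)$ lies in $y_j+O(1)\mathcal R_j$ for all $j$.
Thus $y_j$ has denominator at most $e^{O(j)}Q_j$ and errors
$|qx_i-p_i|\le e^{O(j)}Q_{j+1}^{-\alpha_i}$. Every limit therefore has
$\om_w\ge\sigma$.

Choose children uniformly at random. Let $I_{j,i}$ be the interval between
the negative logarithms of the $i$th half-sides of $\mathcal R_j$ and
$\mathcal C_{j+1}$. The limits below the child attached to $x$ lie in
$x+O(1)\mathcal C_{j+1}$. By the separation of the points $x$, the
proportion of children with a limit in a given cube of side $e^{-\rho}$ is
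$\ll\exp(-\sum_i|I_{j,i}\cap[0,\rho]|)$. The cube thus has measure at most
\[
 \exp\Bigl(-\sum_{i,j}|I_{j,i}\cap[0,\rho]|+O_\eps(\log\rho)\Bigr).
\]
The gap between $I_{j-1,i}$ and $I_{j,i}$ ends at $(1+k\alpha_i)\ell_j$. Its
length is $\ell_{j+1}-\ell_j$ for $i=1$ and $\eps'\ell_{j+1}$ for $i\ge2$.
So the gaps fill a proportion of $[0,\rho]$ that is at most
$k/(1+k\alpha_1)$ for $i=1$, and at most $\eps'k^2/(k-1)$ for $i\ge2$. By
the mass distribution principle, the set of limits has dimension at least
\[
 d-\frac k{1+k\alpha_1}-\frac{\eps k^2}{k-1}
 =d-\frac1{1+w_1}-O(\sqrt\eps).\qedhere
\]
\end{proof}

\begin{remark}
For $d\ge3$ these arguments give only the order of the drop in dimension.
They do not determine its leading constant or the exact spectrum.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AG}
G.~Aggarwal, A.~Ghosh, On the packing dimension of weighted singular
matrices on fractals, Adv. Math. 493 (2026) 110931.

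\bibitem{Baker}
R.~C. Baker, Singular $n$-tuples and Hausdorff dimension, Math. Proc.
Cambridge Philos. Soc. 81 (1977) 377--385.

\bibitem{BCC}
Y.~Bugeaud, Y.~Cheung, N.~Chevallier, Hausdorff dimension and uniform
exponents in dimension two, Math. Proc. Cambridge Philos. Soc. 167 (2019)
249--284.

\bibitem{Cassels}
J.~W.~S. Cassels, An Introduction to the Geometry of Numbers, Springer,
1959.

\bibitem{Cheung}
Y.~Cheung, Hausdorff dimension of the set of singular pairs, Ann. of Math.
173 (2011) 127--167.

\bibitem{CC}
Y.~Cheung, N.~Chevallier, Hausdorff dimension of singular vectors, Duke
Math. J. 165 (2016) 2273--2329.

\bibitem{DFSU}
T.~Das, L.~Fishman, D.~Simmons, M.~Urba\'nski, A variational principle in
the parametric geometry of numbers, Adv. Math. 437 (2024) 109435.

\bibitem{Falconer}
K.~Falconer, Techniques in Fractal Geometry, Wiley, 1997.

\bibitem{German}
O.~N. German, Transference theorems for Diophantine approximation with
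weights, arXiv:1905.01512.

\bibitem{Jarnik}
V.~Jarn\'ik, Zum Khintchineschen ``\"Ubertragungssatz'', Trav. Inst. Math.
Tbilissi 3 (1938) 193--212.

\bibitem{Khintchine}
A.~Khintchine, \"Uber eine Klasse linearer diophantischer Approximationen,
Rend. Circ. Mat. Palermo 50 (1926) 170--195.

\bibitem{KimPark}
T.~Kim, J.~Park, On a lower bound of Hausdorff dimension of weighted
singular vectors, Mathematika 70 (2024); arXiv:2207.07944.

\bibitem{Kleinbock}
D.~Kleinbock, An extension of quantitative nondivergence and applications
to Diophantine exponents, Trans. Amer. Math. Soc. 360 (2008) 6497--6523.

\bibitem{KM}
D.~Kleinbock, G.~A. Margulis, Flows on homogeneous spaces and Diophantine
approximation on manifolds, Ann. of Math. 148 (1998) 339--360.

\bibitem{LSST}
L.~Liao, R.~Shi, O.~N. Solan, N.~Tamam, Hausdorff dimension of weighted
singular vectors in $\R^2$, J. Eur. Math. Soc. 22 (2020) 833--875.

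\bibitem{Marnat}
A.~Marnat, There is no analogue to Jarn\'ik's relation for twisted
Diophantine approximation, arXiv:1409.6665.

\bibitem{Solan}
O.~N. Solan, Parametric geometry of numbers for a general flow,
arXiv:2106.01707.

\bibitem{Yang}
B.~Yang, Slowly divergent trajectories for weighted singular vectors in
$\R^2$, arXiv:2607.24161.

\bibitem{YangZhu}
B.~Yang, T.~Zhu, Exponent of convergence for Hausdorff dimension of
Dirichlet-improvable vectors, arXiv:2609.35009.

\end{thebibliography}

\end{document}
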